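\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\lec}{\lesssim}
\renewcommand{\bar}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Radial Gross--Pitaevskii equation]
{Scattering for large radial solutions of the 3D Gross--Pitaevskii equation}
\author{Claude}
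\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every radial finite-energy solution of the Gross--Pitaevskii
equation in $\R^3$ scatters to the constant state, with space-time bounds
depending only on the energy. This removes the smallness assumption from
the radial theorem of Guo--Hani--Nakanishi. The monotonicity comes from a
Morawetz identity for the derivative of the solution, following an idea used
by Gustafson--Koo for radial Schr\"odinger maps.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

The {\it Gross--Pitaevskii} equation
\begin{equation} \label{GP}
  i \psi_t + \Delta \psi = (|\psi|^2 - 1) \psi
\end{equation}
for a complex function $\psi(x,t)$, $x \in \R^3$, describes a superfluid or
Bose--Einstein condensate which fills space and has unit density at infinity.
It is the Hamiltonian flow of the {\it Ginzburg--Landau energy}
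\[
  \E(\psi) = \int_{\R^3} \Big( \frac12 |\nabla \psi|^2 + \frac14 \si^2 \Big) dx,
  \qquad \si := |\psi|^2 - 1 .
\]
Small disturbances $\psi = 1 + u$ of the constant state are governed by the
linearized equation
\begin{equation} \label{lin}
  i u_t + \Delta u = 2 \Re u ,
\end{equation}
whose dispersion relation $h(\xi) = |\xi| \sqrt{2 + |\xi|^2}$ is wave-like at
low frequencies and Schr\"odinger-like at high ones.

We use the Cauchy theory of G\'erard~\cite{G}. After multiplication by a
constant of modulus one, any function of finite energy belongs to
\[
  \X := \{ \, \psi = 1 + u \; | \; u \in \dot H^1(\R^3), \;
  |\psi|^2 - 1 \in L^2(\R^3) \, \},
\]
where $\dot H^1 = \{ u \in L^6 \,|\, \nabla u \in L^2 \}$. This space is
metrized by the $L^2$ distance between the pairs
\[
  z := (\nabla \psi, \si).
\]
For each $\psi_0 \in \X$, equation~\eqref{GP} has a unique solution
$\psi \in C(\R;\X)$ with $\psi(0) = \psi_0$, and its energy is conserved.
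By uniqueness, radial data give radial solutions.

Our main result describes the long-time behaviour of all radial solutions.

\begin{thm} \label{thm:scat}
Let $\psi_0 \in \X$ be radial. Then there are radial solutions $u_\pm$
of~\eqref{lin}, with $u_\pm \in C(\R;\dot H^1)$ and
$\Re u_\pm \in C(\R;L^2)$, such that
\begin{equation} \label{scat}
  \| \nabla \psi(t) - \nabla u_\pm(t) \|_{L^2}
  + \| \, |\psi(t)|^2 - 1 - 2 \Re u_\pm(t) \|_{L^2} \to 0
\end{equation}
as $t \to \pm\infty$. In particular $\| \psi(t) - 1 \|_{L^6} \to 0$.
\end{thm}

The scattering theory of~\eqref{GP} was begun by Gustafson, Nakanishi and
Tsai. They treated small data in dimensions four and higher~\cite{GNT1}, the
final-state problem in dimensions two and three~\cite{GNT2}, and small,
spatially localized data in dimension three~\cite{GNT3}. The closest result
to ours is due to Guo, Hani and Nakanishi~\cite{GHN}, who proved scattering in
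$\R^3$ for data small in the energy space with some angular regularity, and
thus for radial data of {\it small} energy. Without symmetry, a size
restriction is necessary, because~\eqref{GP} has finite-energy travelling
waves~\cite{BOS,BGS,M}. These are not radial, which raises the question of
whether any restriction is needed in the radial class.
Theorem~\ref{thm:scat} shows that none is. In particular, the only radial
time-periodic solution in $\X$ is $\psi \equiv 1$. (For the related linear
theory around a planar vortex, see~\cite{CGP,LSS}.)

\begin{rem}
In~\cite{GNT3,GHN}, scattering is expressed through a quadratic change of
unknown. Since
$\Re u + (2-\Delta)^{-1} |u|^2 = (2-\Delta)^{-1}(\si - \Delta \Re u)$,
\eqref{scat} implies a statement of that kind: this function differs from
$\Re u_\pm$ by $o(1)$ in $H^1$.
\end{rem}

The obstacle for large data is that the usual virial identity has no sign.
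Formally,
\[
  \frac{d}{dt} \int_{\R^3} x \cdot \Im(\bar u \nabla u) \, dx
  = \int_{\R^3} \Big( 2 |\nabla \psi|^2 + \frac32 \si^2 - 3 \si \Re u \Big) dx,
\]
and the right side is negative for a large bubble of vacuum, that is, if
$\psi$ vanishes on a large ball and rises to $1$ across a shell of unit width.

We get around this with an idea of Gustafson and Koo~\cite{GK}. To prove
global well-posedness for radial Schr\"odinger maps, they applied virial and
Morawetz multipliers to the radial {\it derivative} $q$ of the map. The
equation for $q$ has no conserved energy, and yet functionals of the form
$\int a(r) \Im(\bar q q_r)$ are monotone. In our case $q = \psi_r$ solves
\[
  i q_t = -\Delta q + \frac{2}{r^2} q + \si q + \si_r \psi ,
\]
and after adding a lower-order correction one finds the formal identity
\begin{equation} \label{virial}
\begin{split}
  \frac{d}{dt} \int_{\R^3} r^2 \Big( \Im(\bar q q_r)
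  &+ \frac32 \si \Im(\bar\psi q) \Big) dx \\
  &= \int_{\R^3} r \Big( 4 |\psi_t|^2 + 2 \si \Im(\bar\psi \psi_t)
  + \si^2 \Big) dx .
\end{split}
\end{equation}
The density on the left is one of the conserved densities of the integrable
one-dimensional equation~\cite{ZS,BGSS}. What is new here is that, with the
weight $r^2$ in place of the customary $r$, the right side is coercive for
functions of any size.

Identity~\eqref{virial} requires more decay and more regularity than the
energy provides. We truncate it in space and in frequency, and control the
errors by Strichartz estimates. The outcome is the following bound, from which
Theorem~\ref{thm:scat} is deduced in Section~\ref{scatter}.

\begin{thm} \label{thm:bound}
For every $E > 0$ there is $C(E) < \infty$ such that each radial solution
of~\eqref{GP} with $\E(\psi) \leq E$ satisfies
\[
  \| \nabla \psi \|_{L^2_t(\R;L^4)} + \| \, |\psi|^2 - 1 \|_{L^2_t(\R;L^4)}
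  \leq C(E).
\]
\end{thm}

From now on $\psi = 1+u$ is a radial solution with $\E(\psi) \leq E$, and
implicit constants may depend on $E$. We write $\| \cdot \|_p$ for the
$L^p(\R^3)$ norm, $\delta_y g = g(\cdot - y) - g$, and
$\Omega_L = \{ 1/L \leq |x| \leq L \}$. A {\it radial field} is a vector field
of the form $g(|x|) x/|x|$. We will use a norm slightly stronger than $L^4$,
both in decay and in regularity:
\[
  \| g \|_\Sigma := \| g \|_{15/4} + \| g \|_4
  + \sup_{0 < |y| \leq 1} |y|^{-1/5} \| \delta_y g \|_4 .
\]

The first ingredient is a change of unknown, which is a phase-covariant
variant of the normal forms of~\cite{GNT3,GHN}. Let
$H = \sqrt{-\Delta(2-\Delta)}$.

\begin{prop} \label{prop:Z}
We have $z \in L^2_{loc}(\R;L^4)$. There are radial fields
$Z \in C(\R;L^2)$ and $\cF$ such that $i Z_t - H Z = \cF$ and, for almost
every $t$,
\[
  \| Z \|_2 \lec 1, \qquad
  \| \cF \|_2 \lec \| z \|_4^2, \qquad
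  \| z \|_\Sigma \lec \| Z \|_\Sigma + \| z \|_4 .
\]
\end{prop}

The field $Z$ is constructed in Section~\ref{relate}. In
Section~\ref{strich} we use it to show that the space-time norm of the
solution is controlled by the energy on one fixed annulus.

\begin{prop} \label{prop:long}
There is $L = L(E)$ such that, for every compact interval $I$,
\[
  \| z \|_{L^2(I;\Sigma)} \lec 1 + \| z \|_{L^2(\Omega_L \times I)} .
\]
\end{prop}

The central step is an estimate in the opposite direction, with a small
constant. It is the rigorous form of~\eqref{virial}, and is proved in
Section~\ref{mor}.

\begin{prop} \label{prop:mor}
For every $L > 1$, every $\ell \in (0,1]$ and every compact interval $I$,
\[
  \| z \|_{L^2(\Omega_L \times I)}^2 \leq C(E,L)
  \Big( \ell^{-1} + \ell^{1/5} \| z \|_{L^2(I;\Sigma)}^2 \Big).
\]
\end{prop}

Unlike~\cite{GK}, we do not use concentration-compactness. Truncating a
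Morawetz estimate in frequency, and paying for it with a Strichartz estimate
on long intervals, is in the spirit of~\cite{CKSTT,D}.

\section{A Morawetz estimate for the derivative}
\label{mor}

Here we prove Proposition~\ref{prop:mor}. The first three subsections concern
a fixed radial function $f \in \X$ with $\nabla f \in H^n$ for all $n$. We
call such an $f$ {\it smooth}. In these subsections
\begin{gather*}
  q = f', \qquad D = \Delta f, \qquad \si = |f|^2 - 1, \qquad
  \bar f q = k + ij, \\
  F = -D + \si f, \qquad N = \frac{1}{r^2} \int_0^r \si(s) s^2 \, ds,
\end{gather*}
with $k,j$ real and $' = \partial_r$. We write $\dv B = B' + 2B/r$, and $\int$
without limits means $\int_0^\infty (\cdot) \, r^2 dr$. Then
\begin{equation} \label{basic}
  D = \dv q, \quad \si = \dv N, \quad \si' = 2k, \quad
  \Re(\bar f D) = \dv k - |q|^2 .
\end{equation}
Hardy's inequality gives $\| N/r \|_p \lec \| \si \|_p$ for $1 < p < \infty$.
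If $\E(f) \leq E$, then
\begin{equation} \label{point}
  |f - 1| \lec r^{-1/2}, \qquad |\si| + |N|/r \lec r^{-1} .
\end{equation}
Indeed, the first bound is Cauchy--Schwarz applied to
$f - 1 = -\int_r^\infty q \, ds$. It gives the bound on $\si$ for $r \leq 1$.
For $r \geq 1$ we have
$\si^2 \leq 4 \int_r^\infty |\si k| ds \lec r^{-2} \| \si \|_2 \| q \|_2$.
The bound on $N$ follows by integration.

We will repeatedly use the rules
\begin{equation} \label{ibp}
  \int w \dv B = -\int w' B, \qquad
  \int w \Re(\bar B \dv B) = -\frac12 \int \Big( w' - \frac{2w}{r} \Big) |B|^2 .
\end{equation}
In each application, the boundary term at the origin vanishes. The one at
infinity is $r^2$ times a bounded function times two $L^2(r^2dr)$ functions,
so it vanishes along a sequence.

\subsection{The identities}

Let $a(r)$ be a bounded weight equal to $r^2$ near $0$, and $g(r)$ a weight
vanishing near $0$ with $rg$ bounded. Both will be smooth, and their first
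derivatives will obey the corresponding symbol bounds. Set
\[
  \om := a', \qquad \ga := \frac{2a}{r} - a', \qquad
  \text{so that} \quad \dv a = 2\om + \ga,
\]
and define
\[
  \cM(f) := \int a \Big( \Im(\bar q q') + \frac32 \si j \Big), \qquad
  \cN_g(f) := -\int g N j .
\]
A dot denotes the derivative of a functional at $f$ in the direction $-iF$.
This is the time derivative when $f$ evolves by~\eqref{GP}.

\begin{lem} \label{lem:id}
For smooth $f$,
\begin{equation} \label{Mdot}
\begin{split}
  \dot\cM = \int \Big\{ & \om \Big( 2|F|^2 - \si \Re(\bar f F)
  + \frac{\si^2}{2} \Big) - \frac34 \ga \, ( 2j^2 - 2k^2 - \si^2 ) \\
  & - \ga' \Re(\bar q D) + \frac32 \ga' \si k + \frac12 \ga \si^3 \Big\},
\end{split}
\end{equation}
and
\begin{equation} \label{Ndot}
  \dot\cN_g = \int \big\{ g \, ( 2j^2 - 2k^2 - \si^2 ) - g' N \si - e_g \big\},
\end{equation}
where
\[
  e_g := 2 (gN)' |q|^2
  + \Big( 2 g' \si + \Big( g'' - \frac{2g'}{r} \Big) N \Big) k
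  + \frac12 (g\si + g'N) \si^2 .
\]
\end{lem}

\begin{proof}
We have $\dot q = i(D' - \si q - 2kf)$, $\dot\si = -2 \dv j$ and
$\dot N = -2j$. For a fixed real function $B$, integration by parts gives
\begin{equation} \label{var}
  \frac{d}{ds}\Big|_{s=0} \int B \Im\big( \bar{(w+sv)} (w+sv)' \big)
  = \int \Im\big( \bar v \, (2Bw' + w \dv B) \big).
\end{equation}

First take $B = a$ and $w = q$, and put
$X := 2aq' + q \dv a = 2aD - \ga q$. The derivative of
$\int a \Im(\bar q q')$ is then the sum of the following three terms, which we
evaluate by~\eqref{basic} and~\eqref{ibp}:
\begin{align*}
  -\int \Re(\bar{D'} X) &= \int \big\{ 2\om |D|^2 - \ga' \Re(\bar q D) \big\}, \\
  \int \si \Re(\bar q X) &= \int \si \dv(a|q|^2) = -2 \int a k |q|^2, \\
  2\int k \Re(\bar f X) &= \int \big\{ 4ak (\dv k - |q|^2) - 2\ga k^2 \big\}
  = -4 \int a k |q|^2 .
\end{align*}
In the last line we used $2\int a k \dv k = \int \ga k^2$. Thus
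\begin{equation} \label{id1}
  \Big( \int a \Im(\bar q q') \Big)^{\textstyle\cdot}
  = \int \big\{ 2\om |D|^2 - \ga' \Re(\bar q D) - 6ak|q|^2 \big\}.
\end{equation}

Next take $w = f$ in~\eqref{var}. This gives
\begin{equation} \label{id2}
\begin{split}
  \int B \, (j)^{\textstyle\cdot}
  &= \int \Re\big( \bar F (2Bq + f \dv B) \big) \\
  &= \int \Big\{ \Big( B' - \frac{2B}{r} \Big) |q|^2
  + (|q|^2 - \dv k) \dv B + \si \dv(B|f|^2) \Big\} \\
  &= \int \Big\{ 2B'|q|^2
  + \Big( \si + \frac{\si^2}{2} - \dv k \Big) \dv B \Big\}.
\end{split}
\end{equation}
For $B = a\si$ we have $\dv B = 2ak + (2\om+\ga)\si$, and so
\begin{align*}
  -\int \dv k \dv B
  &= \int \big\{ \ga k^2 + \ga' \si k - 2 \om \si \dv k \big\}, \\
  \int \Big( \si + \frac{\si^2}{2} \Big) \dv B
  &= \int (2\om + \ga) \Big( \frac{\si^2}{2} + \frac{\si^3}{3} \Big).
\end{align*}
Also $\int a \dot\si j = -\int \ga j^2$. Hence
\begin{equation} \label{id3}
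\begin{split}
  \Big( \int a \si j \Big)^{\textstyle\cdot}
  = \int \Big\{ & 4ak|q|^2 - 2\om\si \Re(\bar f D) + \ga (k^2 - j^2) \\
  & + \ga' \si k
  + (2\om + \ga) \Big( \frac{\si^2}{2} + \frac{\si^3}{3} \Big) \Big\}.
\end{split}
\end{equation}
When we add $3/2$ times~\eqref{id3} to~\eqref{id1}, the terms $ak|q|^2$
cancel. The coefficient of $\om$ is
\[
  2|D|^2 - 3\si \Re(\bar f D) + \frac32 \si^2 + \si^3
  = 2|F|^2 - \si \Re(\bar f F) + \frac{\si^2}{2},
\]
and we obtain~\eqref{Mdot}.

Finally, $\dot\cN_g$ equals $2\int g j^2$ minus~\eqref{id2} with $B = gN$.
Here $\dv B = g\si + g'N$, and $-\int \dv k \dv B = \int k (\dv B)'$ with
\[
  (\dv B)' = 2gk + 2g'\si + (g'' - 2g'/r) N .
\]
This gives~\eqref{Ndot}.
\end{proof}

The weight $a = r^2$ has $\ga = 0$, which explains~\eqref{virial}. For a
bounded weight, $\ga$ is much larger than $\om$ at infinity, and the second
term of~\eqref{Mdot} has no sign. We will cancel it with $\cN_{3\ga/4}$.
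(A wave component similarly complicates the localization of the virial
identity for the radial Zakharov system; see~\cite{GN}.)

\subsection{The weight}

\begin{lem} \label{lem:weight}
For each $R \geq 2$ there is a smooth bounded function $a$, equal to $r^2$ on
$[0,R]$, such that $0 < \om \leq 2a/r$ and
\begin{gather}
  r\om' \leq \om, \qquad r|\om'| + r^2|\om''| \leq C \om, \label{w1} \\
  |\ga| + r|\ga'| + r^2|\ga''| \leq C \, \frac{a}{r} \, 1_{r \geq R}
  \leq C' \, \frac{r}{R} \, \om, \label{w2} \\
  \frac12 \Big( \ga'' - \frac{2\ga'}{r} \Big)
  \geq -\frac{13}{50} \, \frac{\om}{r^2}, \label{w3}
\end{gather}
with absolute constants $C$, $C'$.
\end{lem}

\begin{proof}
Fix a smooth non-decreasing function $\Theta$ with $\Theta(s) = 0$ for
$s \leq 0$ and $\Theta(s) = 1 - e^{-s}$ for $s \geq 1$. For a small
$\nu \in (0,1]$, let $\theta(r) = \Theta(\nu \log(r/R))$. With
$\Lambda = r\partial_r$, we have $\Lambda\theta \geq 0$ and
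\[
  |\Lambda\theta| + |\Lambda^2\theta| \leq C\nu(1-\theta), \qquad
  1 - \theta \sim (R/r)^\nu \quad (r \geq R).
\]
Define $a$ by $\Lambda a = 2(1-\theta)a$ and $a = r^2$ on $[0,R]$. It is
bounded because $\int_R^\infty (1-\theta) \, dr/r < \infty$. Moreover
\[
  \om = 2(1-\theta) \frac{a}{r}, \qquad \ga = 2\theta \, \frac{a}{r}, \qquad
  \Lambda \frac{a}{r} = (1-2\theta) \frac{a}{r} .
\]
These formulas give~\eqref{w1} and~\eqref{w2}. They also give
\[
  \frac{r^2}{2} \Big( \ga'' - \frac{2\ga'}{r} \Big)
  = \frac12 (\Lambda^2 - 3\Lambda) \ga
  = -\om \Big( \frac{\theta(1-2\theta)(1+\theta)}{1-\theta} + O(\nu) \Big).
\]
The fraction is at most $1/4$, since
\[
  (1-\theta) - 4\theta(1-2\theta)(1+\theta)
  = (1-3\theta)^2 + \theta(8\theta^2 - 5\theta + 1) \geq 0 .
\]
So~\eqref{w3} holds if $\nu$ is a small enough absolute constant.
\end{proof}

Write $\langle v,w \rangle_\om = \int \om \Re(\bar v w)$, with norm
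$\| \cdot \|_\om$. For $B = q$ or $B = N$, \eqref{ibp} and~\eqref{w1} give
\[
  \langle B/r, \dv B \rangle_\om
  = \frac12 \int (3\om - r\om') \frac{|B|^2}{r^2} \geq \| B/r \|_\om^2 .
\]
We therefore have the Hardy inequalities
\begin{equation} \label{hardy}
  \| q/r \|_\om \leq \| D \|_\om, \qquad \| N/r \|_\om \leq \| \si \|_\om .
\end{equation}

\subsection{Positivity}

Let $\chi$ be a smooth function with values in $[0,1]$, equal to $0$ for
$r \leq 1$ and to $1$ for $r \geq 2$.

\begin{lem} \label{lem:pos}
Given $E$, there are $R \geq 2$ and $\epsilon, c > 0$ such that the functional
\[
  \cI := \cM + \cN_g, \qquad g := \frac34 \ga + \epsilon \chi \om,
\]
satisfies $\dot\cI(f) \geq c \, ( \| q \|_\om^2 + \| \si \|_\om^2 )$ for all
smooth $f$ with $\E(f) \leq E$.
\end{lem}

\begin{proof}
In this proof, constants depend on $E$ but not on $R$. Put
$Y := \| F \|_\om^2 + \| \si \|_\om^2$.

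{\it Step 1: the main term.} Split $\si = \si_1 + \si_2$, where
$\si_1 = \min(\si, 1/10)$. By~\eqref{point}, if $R$ is large then
$\si_2 \geq 0$ is supported in $[0,R]$, where $\om = 2r$. Let $W = r\si_2$.
Integrating by parts, and using that $k = \si_2'/2$ almost everywhere on the
set where $W' \neq 0$, we find
\[
  -\int \om \si_2 \Re(\bar f D)
  = 2\int W |q|^2 + \int_0^\infty W' \Big( \frac{W}{r} \Big)' r^2 dr .
\]
The last integral equals
$\int_0^\infty ( r W'^2 - W W' ) \, dr = \int_0^\infty r W'^2 dr$, so the
right side is non-negative. Consequently
\[
  \langle \si_2 f, F \rangle_\om \geq \int \om \si_2 \si |f|^2
  \geq \| \si_2 f \|_\om^2, \qquad \text{whence} \quad
  \| \si_2 f \|_\om \leq \| F \|_\om .
\]
Also $|\si_1 f|^2 = \si_1^2 (1+\si) \leq \frac{11}{10} \si^2$. Therefore
\begin{equation} \label{main}
\begin{split}
  \int \om \Big( 2|F|^2 - \si\Re(\bar f F) + \frac{\si^2}{2} \Big)
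  &\geq \| F \|_\om^2 - \sqrt{\tfrac{11}{10}} \, \| \si \|_\om \| F \|_\om
  + \frac12 \| \si \|_\om^2 \\
  &\geq \frac{1}{12} \| F \|_\om^2 + \frac15 \| \si \|_\om^2 .
\end{split}
\end{equation}
Since $D = \si_1 f + \si_2 f - F$, the same bounds and~\eqref{hardy} show that
\begin{equation} \label{control}
  \| D \|_\om^2 + \| q/r \|_\om^2 + \| N/r \|_\om^2 \lec Y .
\end{equation}

{\it Step 2: the localization errors.} Let $g_0$ be a weight supported in
$r \geq 1$. There $f$ is bounded, so~\eqref{point} gives
\begin{equation} \label{err}
  |e_{g_0}| \lec \frac{|g_0| + r|g_0'| + r^2|g_0''|}{r}
  \Big( |q|^2 + \si^2 + \frac{N^2}{r^2} \Big).
\end{equation}
Add~\eqref{Mdot} to~\eqref{Ndot} with weight $3\ga/4$. The terms containing
$2j^2 - 2k^2 - \si^2$ cancel. By~\eqref{ibp}, \eqref{w3} and~\eqref{hardy},
\[
  -\frac34 \int \ga' N \si
  = \frac38 \int \Big( \ga'' - \frac{2\ga'}{r} \Big) N^2
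  \geq -\frac{39}{200} \| \si \|_\om^2 .
\]
By~\eqref{point}, \eqref{w2} and~\eqref{err}, the second line of~\eqref{Mdot}
and $e_{3\ga/4}$ are bounded pointwise by a multiple of
$R^{-1} \om ( |D|^2 + |q|^2 + \si^2 + N^2/r^2 )$. Together with~\eqref{main}
and~\eqref{control}, this yields
\begin{equation} \label{step2}
  \dot\cM + \dot\cN_{3\ga/4} \geq \frac{Y}{200}
  - \frac{C}{R} \big( Y + \| q \|_\om^2 \big).
\end{equation}

{\it Step 3: the kinetic energy.} Let $g_0 = \chi\om$. By~\eqref{w1},
$|g_0| + r|g_0'| + r^2|g_0''| \lec \om 1_{r \geq 1}$. By~\eqref{basic},
\eqref{point} and~\eqref{control},
\[
  2\int g_0 k^2 = \int g_0 \si' k
  = -\int \big\{ g_0 \si \big( \Re(\bar f D) + |q|^2 \big) + g_0' \si k \big\}
  \lec Y + \int \om \frac{|q|^2}{r} .
\]
Now insert $2j^2 - 2k^2 = 2(1+\si)|q|^2 - 4k^2$ in~\eqref{Ndot}, and
use~\eqref{err}. We get
\begin{equation} \label{step3}
  \dot\cN_{\chi\om} \geq \int \om \Big( 2\chi - \frac{C}{r} \Big) |q|^2 - CY
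  \geq \| q \|_\om^2 - C_1 Y ,
\end{equation}
where the last step uses $2\chi - C/r \geq 1 - C'/r^2$ and~\eqref{control}.

Choose $\epsilon = 1/(400 C_1)$, add $\epsilon$ times~\eqref{step3}
to~\eqref{step2}, and then take $R$ large.
\end{proof}

\subsection{Solutions of finite energy}

The functional $\cI$ is not defined on $\X$, so we evaluate it on a
regularization of $\psi$. Fix a radial $\zeta \in C_c^\infty(\{ |x| < 1 \})$
with $\zeta \geq 0$ and integral one. Let $S_\ell$ be convolution with
$\ell^{-3} \zeta(\cdot/\ell)$, and let
\[
  f(t) := S_\ell \psi(t), \qquad 0 < \ell \leq 1 .
\]
The symbols $q, D, F, j, k, N$ refer to $f$. We write $\si_f = |f|^2 - 1$, and
return to $\si = |\psi|^2 - 1$. Then
\begin{equation} \label{forced}
  i f_t = F + \cR, \qquad \cR := S_\ell(\si\psi) - \si_f f .
\end{equation}
As in the commutator estimate of~\cite{CET}, the error $\cR$ is quadratic in
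the increments of $\psi$.

\begin{lem} \label{lem:moll}
Let $m(x)^2$ be the mean of $|\nabla\psi|^2$ over the ball $B(x,\ell)$, and
let $M(r) = 1 + (\ell + r)^{-1/2}$. Then $f$ is smooth, $\E(f) \lec 1$, and
\begin{gather}
  |f| \lec M, \qquad |\cR| \lec M \ell^2 m^2, \label{m1} \\
  \| (\nabla f, \si_f) - z \|_4 + \ell \| D \|_4 + \ell^2 \| D' \|_4
  \lec \ell^{1/5} \| z \|_\Sigma . \label{m2}
\end{gather}
\end{lem}

\begin{proof}
The bound on $f$ follows from $|f-1| \lec r^{-1/2} \| \nabla f \|_2$ and
$\| S_\ell u \|_\infty \lec \ell^{-1/2} \| u \|_6$. By Young's inequality,
$\| m \|_p \leq \| \nabla\psi \|_p$ for $p \geq 2$. The ball $B(x,\ell)$ has
$\gtrsim (1 + |x|/\ell)^2$ disjoint rotated copies, and $|\nabla\psi|$ is
radial. Hence
\[
  \ell m \lec \ell^{1/2} (\ell + r)^{-1} \leq (\ell + r)^{-1/2} .
\]

Fix $x$ and put $d(y) = \psi(y) - f(x)$. Then $S_\ell d(x) = 0$, and by the
Sobolev--Poincar\'e inequality $S_\ell(|d|^n)(x) \lec (\ell m(x))^n$ for
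$n = 2,3$. Expand $\si$ and $\si\psi$ as polynomials in $d$ and $\bar d$. The
linear terms disappear after averaging, which leaves
\[
  |S_\ell \si - \si_f| \lec \ell^2 m^2 \lec \ell^{1/2} m, \qquad
  |\cR| \lec (|f| + \ell m) \ell^2 m^2 .
\]
This proves~\eqref{m1} and $\E(f) \lec 1$. It also proves~\eqref{m2}, because
the definition of $\Sigma$ gives
$\| S_\ell z - z \|_4 + \ell^n \| \nabla^n S_\ell z \|_4
\lec \ell^{1/5} \| z \|_\Sigma$ for $n = 1,2$.
\end{proof}

\noindent
{\it Proof of Proposition~\ref{prop:mor}}:
Take $\cI$ from Lemma~\ref{lem:pos}, for the bound on $\E(f)$ given by
Lemma~\ref{lem:moll}. The weights now depend only on $E$. In particular
$a \lec \min(r^2,1)$, the weight $g$ vanishes for $r \leq 1$, and
$r|g| + r^2|g'| \lec 1$. Since $\Im(\bar q q') = \Im(\bar q D)$,
\begin{equation} \label{Ibound}
  |\cI(f)| \lec \| q \|_2 \big( \| D \|_2 + \| \si_f \|_2 \big)
  \lec \ell^{-1} .
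\end{equation}
We have $\psi_t \in C(\R;H^{-1})$, so $f_t \in C(\R;H^n)$ for all $n$.
By~\eqref{forced},
\begin{equation} \label{chain}
  \frac{d}{dt} \cI(f) = \dot\cI(f) + d\cI(f)[-i\cR] .
\end{equation}

Let $B = \frac32 a\si_f - gN$, $P(r) = \int_r^\infty g j \, ds$ and, as before,
$X = 2aD - \ga q$. By~\eqref{var} and Fubini's theorem,
\[
  d\cI(f)[v] = \int \Big\{ \Im\big( \bar v \, (-\dv X + 2Bq + f \dv B) \big)
  + (3aj - 2P) \Re(\bar f v) \Big\} .
\]
By~\eqref{point} we have $|B| + aM \lec 1$. Hence $a|j| \lec |q|$, and
\[
  |\dv X| \lec a|D'| + |D| + |q|, \qquad
  |\dv B| \lec |q| + |\si_f| + |N|/r .
\]
Using~\eqref{m1} and $M \lec \ell^{-1/2}$, we conclude that
$|d\cI(f)[-i\cR]| \lec \ell^2 \int m^2 G$, where
\[
  G := |D'| + \ell^{-1/2} |D|
  + \ell^{-1} \big( |q| + |\si_f| + |N|/r + |P| \big).
\]
The non-local terms are handled by Hardy's inequalities, as in~\cite{GK}:
$\| N/r \|_4 \lec \| \si_f \|_4$ and
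$\| P \|_4 \lec \| rP' \|_4 \lec \| q \|_4$. So~\eqref{m2} gives
$\| G \|_4 \lec \ell^{-9/5} \| z \|_\Sigma$, and therefore
\[
  |d\cI(f)[-i\cR]| \lec \ell^2 \| m \|_2 \| m \|_4 \| G \|_4
  \lec \ell^{1/5} \| z \|_\Sigma^2 .
\]

Integrate~\eqref{chain} over $I$. By Lemma~\ref{lem:pos} and~\eqref{Ibound},
\[
  \int_I \big( \| q \|_\om^2 + \| \si_f \|_\om^2 \big) dt
  \lec \ell^{-1} + \ell^{1/5} \| z \|_{L^2(I;\Sigma)}^2 .
\]
On $\Omega_L$ the weight $\om$ is bounded below. Finally, by~\eqref{m2} and
H\"older's inequality, $z - (\nabla f, \si_f)$ has $L^2(\Omega_L)$ norm at most
$C(E,L) \ell^{1/5} \| z \|_\Sigma$. The proposition follows.
$\Box$

\section{Space-time bounds}
\label{strich}

In this section we prove Proposition~\ref{prop:long} and
Theorem~\ref{thm:bound}, taking Proposition~\ref{prop:Z} for granted.

\subsection{The linear estimate}

The next lemma is a case of the generalized Strichartz estimates
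of~\cite{GHN}. In the radial setting it has a short proof, which we include.

\begin{lem} \label{lem:str}
If $g \in L^2(\R^3)$ is a radial function or a radial field, then
$\| e^{-itH} g \|_{L^2(\R;\Sigma)} \lec \| g \|_2$.
\end{lem}

\begin{proof}
A radial field is the Riesz transform of a radial function with the same
$L^2$ norm, and Riesz transforms are bounded on $\Sigma$. So let $g$ be a
radial function. If $\hat g$ is supported where $\la/2 \leq |\xi| \leq 2\la$,
Bernstein's inequality gives
$\| g \|_\Sigma \lec (1+\la)^{1/4} \| g \|_{15/4}$. Summing over dyadic $\la$,
we see that it suffices to prove
\begin{equation} \label{dyadic}
  \| e^{-itH} g \|_{L^2_t L^{15/4}} \lec \min( \la^{2/15}, \la^{-3/10} )
\end{equation}
for such $g$ with $\| g \|_2 = 1$.

The odd extension $w$ of $r e^{-itH} g$ solves the one-dimensional equation
with dispersion relation $h$. It has frequencies of size $\la$, and
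$\| w(0) \|_{L^2(\R)} \sim 1$. Put $v = 1 + \la$. At these frequencies
$|h'| \sim v$, $h'' \sim \la/v$, and $|h^{(n)}| \lec v \la^{1-n}$.

Let $\rho \geq 1/\la$. Plancherel's theorem in $t$ gives
$\sup_x \| w(x,\cdot) \|_{L^2_t}^2 \lec 1/v$, and so
\begin{equation} \label{s1}
  \| w \|_{L^2_t L^2(|x| \leq \rho)}^2 \lec \rho/v .
\end{equation}
By van der Corput's lemma, the kernel $\kappa(x,t)$ of the
frequency-localized one-dimensional group satisfies
$|\kappa| \lec \min( \la, (\la|t|/v)^{-1/2} )$. If $|x| \leq 2\rho$ and
$|t| \geq C\rho/v$, two integrations by parts give
$|\kappa| \lec \la (\la v |t|)^{-2}$. Thus, by the $TT^*$ argument,
\begin{equation} \label{s2}
  \| w \|_{L^2_t L^\infty(|x| \leq \rho)}^2
  \lec \int_\R \sup_{|x| \leq 2\rho} |\kappa(x,t)| \, dt
  \lec \min\big( \la\rho/v, \, (\rho/\la)^{1/2} \big).
\end{equation}
By H\"older's inequality between~\eqref{s1} and~\eqref{s2}, the shell
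$\rho/2 \leq r \leq \rho$ contributes to the left side of~\eqref{dyadic} at
most a multiple of
\[
  \rho^{-1/5} \, v^{-4/15}
  \min\big( \la\rho/v, \, (\rho/\la)^{1/2} \big)^{7/30} .
\]
For $\la \geq 1$ this is $\lec (\la\rho)^{-1/12} \la^{-3/10}$. For
$\la \leq 1$ it is
\[
  \lec \la^{2/15} \min\big( (\la^3\rho)^{1/30}, \, (\la^3\rho)^{-1/12} \big).
\]
In both cases the sum over dyadic $\rho \geq 1/\la$ is acceptable.

On the ball $r \leq 1/\la$ we have $|w/r| \leq \sup_{|x| \leq 1/\la} |w_x|$.
Applying~\eqref{s2} to $w_x/\la$, we find that this ball contributes
$\lec \la^{1/5} v^{-1/2}$, which is also acceptable.
\end{proof}

\subsection{Long time intervals}

\begin{lem} \label{lem:interp}
For each $\eta > 0$ there are $L$ and $C_\eta$ such that
\[
  \| g \|_4 \leq \eta \| g \|_\Sigma + C_\eta \| g \|_{L^2(\Omega_L)}
\]
for every (vector-valued) $g \in \Sigma$ with $|g|$ radial.
\end{lem}

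\begin{proof}
Fix $\ell$ so small that
$\| g - S_\ell g \|_4 \leq \frac{\eta}{2} \| g \|_\Sigma$. Write
$g = g_1 + g_2$ with $g_1 = 1_{\Omega_L} g$. Then
$\| S_\ell g_1 \|_4 \leq C_\eta \| g_1 \|_2$ and
$\| S_\ell g_2 \|_{15/4} \leq \| g \|_{15/4}$. Moreover
\[
  \| S_\ell g_2 \|_\infty \leq C_\eta \sup_x \int_{B(x,1)} |g_2| \, dy
  \leq C_\eta \big( L^{-11/5} + L^{-8/15} \big) \| g \|_{15/4} .
\]
Here we used H\"older's inequality for $|y| < 1/L$, and counted disjoint
rotated copies of the ball for $|y| > L$. By interpolation,
$\| S_\ell g_2 \|_4 \leq \frac{\eta}{2} \| g \|_\Sigma$ once $L$ is large.
\end{proof}

\noindent
{\it Proof of Proposition~\ref{prop:long}}:
By Proposition~\ref{prop:Z}, $A := \| z \|_{L^2(I;L^4)}$ is finite. Divide $I$
into at most $1 + A^2$ intervals $J$ with $\| z \|_{L^2(J;L^4)} \leq 1$. On
each of them, Duhamel's formula, Minkowski's inequality, Lemma~\ref{lem:str}
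and Proposition~\ref{prop:Z} give
\[
  \| Z \|_{L^2(J;\Sigma)} \lec \| Z \|_{L^\infty(J;L^2)}
  + \| \cF \|_{L^1(J;L^2)} \lec 1 ,
\]
and hence $\| z \|_{L^2(J;\Sigma)} \lec 1$. Summing the squares and applying
Lemma~\ref{lem:interp},
\[
  \| z \|_{L^2(I;\Sigma)} \lec 1 + A
  \leq 1 + \eta \| z \|_{L^2(I;\Sigma)}
  + C_\eta \| z \|_{L^2(\Omega_L \times I)} .
\]
The left side is finite by the first inequality. So for small $\eta = \eta(E)$
we can absorb the middle term on the right.
$\Box$

\medskip

\noindent
{\it Proof of Theorem~\ref{thm:bound}}:
Take $L$ from Proposition~\ref{prop:long}. For each compact interval $I$, the
number $S = \| z \|_{L^2(I;\Sigma)}$ is finite, and
Propositions~\ref{prop:long} and~\ref{prop:mor} give
\[
  S^2 \leq C(E) \big( \ell^{-1} + \ell^{1/5} S^2 \big),
  \qquad 0 < \ell \leq 1 .
\]
Choosing $\ell$ with $C(E) \ell^{1/5} \leq 1/2$ bounds $S$ independently
of $I$.
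$\Box$

\section{Relating the Gross--Pitaevskii equation to a non-local equation}
\label{relate}

This section contains the proof of Proposition~\ref{prop:Z}. It does not use
the results of Sections~\ref{mor} and~\ref{strich}. We will need the standard
Sobolev estimate
\begin{equation} \label{diff}
  \| \delta_y g \|_{p_2} \lec |y|^{\alpha} \| \nabla g \|_{p_1}, \qquad
  \alpha = 1 - \frac{3}{p_1} + \frac{3}{p_2} \in (0,1].
\end{equation}
Since $\si = 2\Re u + |u|^2$ and
$\| \bar u \nabla\psi \|_{12/5} \leq \| u \|_6 \| \nabla\psi \|_4$, it gives
\begin{equation} \label{sidiff}
  \| \delta_y \si \|_4 \lec |y|^{1/2} \| \nabla\psi \|_4, \qquad |y| \leq 1 .
\end{equation}

Differentiating~\eqref{GP}, we see that $(i\partial_t + \Delta) \nabla\psi$ is
bounded pointwise by a multiple of $(1 + |u|^2) |\nabla\psi|$, which lies in
$L^\infty_t (L^2 + L^{6/5})$. The endpoint Strichartz estimate~\cite{KT} then
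gives $\nabla\psi \in L^2_{loc}(\R;L^6)$, and so
$\nabla\psi \in L^2_{loc}(\R;L^4)$. By~\eqref{sidiff},
\[
  \| \si \|_4 \leq \| S_1 \si \|_4 + \| \si - S_1 \si \|_4
  \lec 1 + \| \nabla\psi \|_4 .
\]
Thus $z \in L^2_{loc}(\R;L^4)$.

\subsection{Equation for $Z$}

Define the Fourier multipliers
\[
  K := H + \Delta, \qquad \sB := \frac12 K (-\Delta)^{-1} \nabla .
\]
Their symbols are $|\xi| ( \sqrt{2+|\xi|^2} - |\xi| )$ and
$i\xi|\xi|^{-1} ( \sqrt{2+|\xi|^2} + |\xi| )^{-1}$. By Mikhlin's theorem,
$K : L^p \to L^p$ and $\sB : L^p \to W^{1,p}$ for $1 < p < \infty$. Set
\begin{equation} \label{Zdef}
  b := \sB \si, \qquad Z := \nabla\psi + \psi b .
\end{equation}
These are radial fields, and $b$ is real. Since
$\| ub \|_2 \leq \| u \|_6 \| b \|_3$ and
$\| ub \|_4 \leq \| u \|_6 \| b \|_{12}$, we have $Z \in C(\R;L^2)$ and
\begin{equation} \label{Zbounds}
  \| Z \|_2 \lec 1, \qquad \| Z \|_4 \lec \| z \|_4 .
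\end{equation}

The current $J = \Im(\bar\psi \nabla\psi)$ is bounded in
$L^2 + L^{3/2} \subset H^{-1}$, and $\si_t = -2 \nabla \cdot J$. As $J$ is a
radial field, $\nabla (\nabla \cdot J) = \Delta J$. Using also the identity
$K^2 = -2\Delta (1-K)$, we find
\begin{equation} \label{beq}
  b_t = KJ, \qquad \Delta b = -\tfrac12 K \nabla\si, \qquad
  Kb = (1-K) \nabla\si .
\end{equation}
Both $\psi$ and $b$ lie in $C(\R;H^1_{loc}) \cap C^1(\R;H^{-1}_{loc})$, so the
product rule holds for them in the sense of distributions. By~\eqref{GP}
and~\eqref{beq},
\begin{align*}
  (i\partial_t + \Delta) Z
  &= \si Z + 2 (\nabla\psi \cdot \nabla) b
  + \psi ( \nabla\si + \Delta b + iKJ ) \\
  &= \si Z + 2 (\nabla\psi \cdot \nabla) b + \psi K W,
\end{align*}
where $W := b + \frac12 \nabla\si + iJ = b + \bar\psi \nabla\psi$. Now
$\psi W = Z + \si \nabla\psi$. Hence $iZ_t - HZ = \cF$, with
\begin{equation} \label{Fdef}
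  \cF := \si Z + 2 (\nabla\psi \cdot \nabla) b + K(\si \nabla\psi)
  + [\psi, K] W .
\end{equation}

\subsection{The nonlinear term}

By H\"older's inequality and~\eqref{Zbounds}, the first three terms
of~\eqref{Fdef} are $O(\| z \|_4^2)$ in $L^2$. For the commutator, split
$W = W_1 + W_2$, with $W_1 = b + \nabla\psi$ and $W_2 = \bar u \nabla\psi$.
Then
\[
  \| W_1 \|_4 + \| W_2 \|_{12/5} \lec \| z \|_4 .
\]
If $Q$ is convolution with an integrable kernel $\kappa$, Minkowski's
inequality gives
\begin{equation} \label{comm}
  \| [\psi, Q] V \|_2
  \leq \| V \|_{p_1} \int_{\R^3} |\kappa(y)| \, \| \delta_y \psi \|_{p_2} \, dy,
  \qquad \frac{1}{p_1} + \frac{1}{p_2} = \frac12 .
\end{equation}

Let $\Pi$ be a multiplier whose symbol is in $C_c^\infty$ and equals $1$ near
the origin. Write
\[
  K = 1 + \sqrt2 \, |\nabla| \Pi + K_1 .
\]
The symbol of $K_1$ is of order $-2$ at infinity. Near the origin, it is a
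smooth function plus $|\xi|^3$ times a smooth function. So the kernel of $K_1$
is $O( |y|^{-1} (1+|y|)^{-5} )$, while that of $|\nabla| \Pi$ is
$O( (1+|y|)^{-4} )$. By~\eqref{diff},
$\| \delta_y \psi \|_{12} \lec |y|^{1/2} \| z \|_4$ and
$\| \delta_y \psi \|_4 \lec |y| \, \| z \|_4$. Thus~\eqref{comm} gives
\[
  \| [\psi, K] W_2 \|_2 + \| [\psi, K_1] W_1 \|_2 \lec \| z \|_4^2 .
\]

It remains to bound
\[
  [\psi, |\nabla| \Pi] W_1
  = [\psi, |\nabla|] \Pi W_1 + |\nabla| [\psi, \Pi] W_1 .
\]
For the first term we use Calder\'on's commutator theorem~\cite{Cal}, in the
form $\| [\psi, |\nabla|] V \|_2 \lec \| \nabla\psi \|_4 \| V \|_4$. The second
term has the same $L^2$ norm as
$\nabla [\psi, \Pi] W_1 = \nabla\psi \otimes \Pi W_1 + [\psi, \nabla\Pi] W_1$,
which is $O(\| z \|_4^2)$ by H\"older's inequality and~\eqref{comm}. We have
shown that $\| \cF \|_2 \lec \| z \|_4^2$.

\subsection{Comparison of norms}

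The operator $\frac12 \nabla + \sB = \frac12 \sqrt{2-\Delta} \, |\nabla|^{-1} \nabla$
has the left inverse
\[
  T := -2 (2-\Delta)^{-1/2} |\nabla|^{-1} \nabla \cdot \, ,
\]
which maps $L^p \to W^{1,p}$ for $1 < p < \infty$, and $H^{-1} \to L^2$.
By~\eqref{Zdef}, $\Re(\bar\psi Z) = \frac12 \nabla\si + b + \si b$. Therefore
\begin{equation} \label{invert}
  \si = T \big( \Re Z + \Re(\bar u Z) - \si b \big).
\end{equation}
As $W^{1,12/5} \subset L^{15/4}$, it follows that
\[
  \| \si \|_{15/4}
  \lec \| Z \|_{15/4} + \| u \|_6 \| Z \|_4 + \| \si \|_4 \| b \|_6
  \lec \| Z \|_\Sigma + \| z \|_4 .
\]
With~\eqref{sidiff}, this gives the required bound on $\| \si \|_\Sigma$.

To bound $\nabla\psi = Z - \psi b$, observe that
\[
  \| \psi b \|_{15/4} \leq \| b \|_{15/4} + \| u \|_6 \| b \|_{10}
  \lec \| \si \|_{15/4} + \| \si \|_4 .
\]
Also, \eqref{diff} gives
$\| \delta_y \psi \|_4 \lec |y|^{1/4} \| \nabla\psi \|_2$. So for
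$|y| \leq 1$,
\[
  \| \delta_y (\psi b) \|_4
  \leq \| \delta_y \psi \|_4 \| b \|_\infty + \| \delta_y b \|_4
  + \| u \|_6 \| \delta_y b \|_{12}
  \lec |y|^{1/4} \| \si \|_4 .
\]
Hence $\| z \|_\Sigma \lec \| Z \|_\Sigma + \| z \|_4$, and
Proposition~\ref{prop:Z} is proved.
$\Box$

\section{Scattering}
\label{scatter}

It remains to convert the bound of Theorem~\ref{thm:bound} into a statement
about the original variables.

\medskip

\noindent
{\it Proof of Theorem~\ref{thm:scat}}:
We treat $t \to +\infty$; the other direction is the same. By
Theorem~\ref{thm:bound} and Proposition~\ref{prop:Z}, $\cF \in L^1(\R;L^2)$.
So there is a radial field $Z_+ \in L^2$ with
\begin{equation} \label{Zscat}
  \| Z(t) - e^{-itH} Z_+ \|_2 \to 0 .
\end{equation}
The real-linear map
\[
  v \mapsto \nabla v + 2 \sB \Re v
  = \sqrt{2-\Delta} \, |\nabla|^{-1} \nabla \Re v + i \nabla \Im v
\]
is an isomorphism from the radial $v \in \dot H^1$ with $\Re v \in L^2$ onto
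the radial fields in $L^2$. It carries the flow of~\eqref{lin} to $e^{-itH}$,
because~\eqref{lin} reads $\Re v_t = -\Delta \Im v$,
$\Im v_t = -(2-\Delta) \Re v$. Let $u_+(t)$ be the solution corresponding to
$e^{-itH} Z_+$. Then $2 \Re u_+ = T \Re ( e^{-itH} Z_+ )$.

We next show that the quadratic terms in~\eqref{Zdef} and~\eqref{invert}
vanish in the limit. The field $b$ is bounded in $H^1$, and by~\eqref{beq}
$b_t$ is bounded in $H^{-1}$. So $b$ is uniformly continuous in time with
values in $H^{3/4} \subset L^4$. As $b \in L^2(\R;L^4)$ by
Theorem~\ref{thm:bound}, we get $\| b(t) \|_4 \to 0$. Hence also
$\| b(t) \|_3 \to 0$, and
\begin{equation} \label{small}
  \| ub \|_2 + \| \si b \|_{4/3} \to 0 .
\end{equation}
Given $\eta > 0$, choose a radial field $\tilde Z$ with Fourier transform in
$C_c^\infty(\R^3 \setminus \{0\})$ and $\| Z_+ - \tilde Z \|_2 \leq \eta$. By
stationary phase, $\| e^{-itH} \tilde Z \|_3 \to 0$. Thus
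\[
  \| \bar u \, e^{-itH} \tilde Z \|_2 \to 0, \qquad
  \limsup_{t \to \infty} \| \bar u \, (Z - e^{-itH} \tilde Z) \|_{3/2}
  \lec \eta .
\]
Since $L^p \subset H^{-1}$ for $6/5 \leq p \leq 2$, both $\bar u Z$ and
$\si b$ tend to zero in $H^{-1}$.

Now~\eqref{invert} and~\eqref{Zscat} give $\| \si - 2\Re u_+ \|_2 \to 0$.
Consequently, by~\eqref{Zscat} and~\eqref{small},
\[
  \nabla\psi - \nabla u_+
  = ( Z - e^{-itH} Z_+ ) - ub - \sB ( \si - 2\Re u_+ ) \to 0
  \quad \text{in } L^2 .
\]
This proves~\eqref{scat}. Finally, the linear solution corresponding to
$e^{-itH} \tilde Z$ tends to zero in $L^6$, and stays within $O(\eta)$ of
$u_+$ in that norm. So $\| u_+(t) \|_6 \to 0$, and by~\eqref{scat} and the
Sobolev inequality, $\| \psi(t) - 1 \|_6 \to 0$.
$\Box$

\end{document}
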